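\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bbe}{\boldsymbol{\beta}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\Kl}{Kl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
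\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Bilinear forms with hyper-Kloosterman sums to arbitrary moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving for general bilinear forms with hyper-Kloosterman sums
of any rank, to an arbitrary modulus $q$, as soon as the lengths satisfy
$M,N\geq q^{\delta}$ and $MN\geq q^{3/4+\delta}$. Kowalski, Michel and Sawin
obtained this range for prime moduli. When $q$ has a divisor of the size of a
small power of $q$, we go below the exponent $3/4$. As applications, valid for
every modulus, we bound sums of Kloosterman sums over primes, evaluate the
first moment of a family of $L$-functions of degree $3$, and show that the
coefficients of these $L$-functions have exponent of distribution larger
than $1/2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

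\subsection{Presentation of the results}

Let $q\geq1$ and $k\geq2$ be integers, and let $\bchi=(\chi_1,\dots,\chi_k)$ be
Dirichlet characters modulo $q$. For $x$ coprime to $q$, put
$$
\Kl_k(x;\bchi,q)=\frac1{q^{(k-1)/2}}\sum_{y_1\cdots y_k\equiv x\ (q)}
\chi_1(y_1)\cdots\chi_k(y_k)\,e\Bigl(\frac{y_1+\dots+y_k}{q}\Bigr),
$$
and put $\Kl_k(x;\bchi,q)=0$ for other $x$. Trivial characters give the
hyper-Kloosterman sums $\Kl_k(x;q)$. These sums appear whenever the functional
equation of an $L$-function of degree $k$ is averaged over twists modulo $q$.
The resulting expressions often reduce to bilinear forms
$$
\mathcal B(K,\bal,\bbe)=\sum_{m\in\cM}\sum_{n\in\cN}\alpha_m\beta_nK(mn),
\qquad K(x)=\Kl_k(cx;\bchi,q),\quad (c,q)=1,
$$
where $\cM$ and $\cN$ are intervals of $M$ and $N$ integers and the
coefficients are arbitrary. Estimating each term gives the trivial bound
$q^{o(1)}\|\bal\|_2\|\bbe\|_2(MN)^{1/2}$. The P\'olya--Vinogradov method
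improves on it when one variable is longer than $q^{1/2}$, but many
applications need shorter ranges.

For \emph{prime} $q$, Kowalski, Michel and Sawin obtained a power saving for
$MN\geq q^{7/8+\delta}$ in \cite{KMS1}, and for $MN\geq q^{3/4+\delta}$ in
\cite{KMS2}. They describe the exponent $3/4$ as a barrier comparable to
Burgess's exponent $1/4$. With Fouvry, they have since reached the same range
for a wide class of trace functions \cite{FKMS}, again modulo primes.

For \emph{general} $q$, progress has been confined to $k=2$. Blomer and
Mili\'cevi\'c \cite{BM} treated suitably factorable moduli. For all moduli and
$M=N$, Pascadi \cite{Pa} obtained a power saving for $N>q^{1/2-1/82+\delta}$,
and Mili\'cevi\'c, Qin and Wu \cite{MQW} for $N>q^{10/21+\delta}$. The widest
range so far, $N>q^{13/28+\delta}$, is due to Blomer and Pascadi \cite{BP}. For
$k\geq3$ there are results for special moduli, such as smooth squarefree ones
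\cite{YZ}, but we know of no bound below the P\'olya--Vinogradov range that
holds for all $q$.

We show that the full range of \cite{KMS2} holds for every modulus and every
rank. The tuple $\bchi$ is required to be \emph{admissible}
(Definition~\ref{def-adm}). The trivial tuple is always admissible, and for
prime $q$ admissibility is the hypothesis made in \cite{KMS2}.

\begin{theorem}\label{th-main}
There is an absolute constant $c_0>0$ with the following property. Let
$k\geq2$ and $0<\delta\leq1$. Let $q\geq1$ be any integer, let $\bchi$ be
admissible, and let $K(x)=\Kl_k(cx;\bchi,q)$ with $(c,q)=1$. If
$$
M,N\geq q^{\delta},\qquad MN\geq q^{3/4+\delta},
$$
then for all intervals $\cM$, $\cN$ of lengths $M$, $N$ and all complex
coefficients we have
\begin{equation}\label{eq-main}
\mathcal B(K,\bal,\bbe)\ll\|\bal\|_2\|\bbe\|_2(MN)^{1/2}q^{-c_0\delta^2}.
\end{equation}
The implied constant depends only on $k$ and $\delta$.
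\end{theorem}

For $M=N$ the threshold is thus $q^{3/8}$. It drops further when $q$ has a
small divisor. The next theorem contains the previous one as the case $d=1$.

\begin{theorem}\label{th-gen}
Let $d\leq q^{1/100}$ be a divisor of $q$. Then Theorem~\ref{th-main} remains
true with the condition $MN\geq q^{3/4+\delta}$ replaced by
$$
MN\geq q^{3/4+\delta}d^{-1/4}.
$$
\end{theorem}

By an upper bound sieve, the integers $q$ with no divisor in
$[q^{\theta},q^{1/100}]$ have upper density $O(\theta)$. For all other moduli
the exponent $3/4$ is lowered to $3/4-\theta/4$.

A first consequence concerns sums over primes. For prime $q$ it is due to
Fouvry, Kowalski and Michel \cite{FKM2}.

\begin{corollary}\label{cor-primes}
For every $\delta>0$ there is $\eta>0$ such that, for $K$ and $d$ as above and
$q^{3/4+\delta}d^{-1/4}\leq X\leq q^{1/\delta}$,
$$
\sum_{n\leq X}\Lambda(n)K(n)\ll_{k,\delta}Xq^{-\eta}.
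$$
\end{corollary}

\begin{remark}
(1) Theorem~\ref{th-main} also covers the sums studied in \cite{BP}, which have
kernel $q^{-1/2}S(cm,n;q)$ and are restricted to $(m,n,q)=1$. Indeed, put
$h=(mn,q)$. The kernel vanishes unless $h$ is squarefree and coprime to $q/h$,
and it then equals $\mu(h)h^{-1/2}\Kl_2(c\bar h^2mn;q/h)$. Fix $(m,q)$ and
$(n,q)$ and apply the theorem modulo $q/h$.

(2) Our concern is the range, and $c_0$ is very small. For $k=2$ and $M,N$ near
$q^{1/2}$, the saving in \cite{BP} is much larger. We also do not extend to all
moduli the wider range $MN^2\geq q^{1+\delta}$ that \cite{KMS2} obtains when
$\beta_n=1$.
\end{remark}

\subsection{Applications to $L$-functions of degree $3$}

Let $f$ be a holomorphic Hecke cusp form of level $1$, with normalized
eigenvalues $\lambda_f(n)$. Write $d_f=\lambda_f\star1$ for the coefficients of
$L(f,s)\zeta(s)$. A star on a sum over characters restricts it to primitive
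ones, and $\varphi^*(q)$ is their number.

\begin{theorem}\label{th-moment}
There is an absolute constant $\eta>0$ such that, for all
$q\not\equiv2\pmod 4$,
$$
\frac1{\varphi^*(q)}\ \sideset{}{^*}\sum_{\chi\ (q)}
L(f\otimes\chi,1/2)L(\chi,1/2)=1+O_f(q^{-\eta}).
$$
\end{theorem}

For prime $q$ this is due to Zacharias \cite{Za}, and \cite{KMS2} contains a
twisted version. For related mixed moments of these two $L$-functions, see
\cite{DK,Ch}.

\begin{theorem}\label{th-ap}
There is an absolute constant $\eta>0$ such that, for all $x\geq2$, all
$q\leq x^{1/2+\eta}$ and all $a$ coprime to $q$,
$$
\sum_{\substack{n\leq x\\ n\equiv a\ (q)}}d_f(n)
=\frac1{\varphi(q)}\sum_{\substack{n\leq x\\ (n,q)=1}}d_f(n)
+O_f\Bigl(\frac{x^{1-\eta}}q\Bigr).
$$
\end{theorem}

This is the analogue for $d_f$ of the theorem of Friedlander and Iwaniec
\cite{FI} on the ternary divisor function. An exponent larger than $1/2$ was
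known for prime moduli \cite{KMS1}, for smooth squarefree moduli \cite{YZ} and
for powers of a fixed odd prime \cite{WZ}.

\subsection{Principle of the method}

After Cauchy's inequality we need cancellation in
$\sum_nK(m_1n)\ov{K(m_2n)}$, on average over $m_1$ and $m_2$. For prime $q$ one
uses the shift $n\mapsto n+ab$ of Vinogradov and Karatsuba, as in
\cite{FI,FM,KMS1}. H\"older's inequality then leads to complete sums in three
variables $(r,s_1,s_2)$, depending on a tuple $\bb=(b_1,\dots,b_{2l})$. To reach
the exponent $3/4$ one takes $l$ large and $b\leq q^{\varepsilon}$. One then
needs square-root cancellation for all $\bb$ outside a variety of large
codimension. This is the main geometric theorem of \cite{KMS2}, and we use it
as a black box.

No such statement can be expected modulo $p^j$ with $j\geq2$. There $\Kl_k$ is
a sum of terms $e(kx^{1/k}/p^j)$, so the phases depend on $(s_1,s_2)$ only
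through $s_1^{1/k}-s_2^{1/k}$. The complete sum then counts roots of a
polynomial in $r$, and it is enlarged further by multiple roots, which already
occur in codimension one. Multiple roots are also what restricts Burgess's
classical argument to cubefree moduli.

We therefore never form a complete sum modulo $q$. We select one factor $W$ of
$q$ to supply the cancellation. We then shift only by multiples of an integer
$\rho$ that turns the complementary factor of $K$ into polynomial phases in
$b$. Since $b$ is short there are few such phases, and we can afford to take
the worst one. Write, roughly, $q=q_1u^2q_3$ with $q_1$ and $u$ squarefree and
$q_3$ cubefull. The factor $q_3$ contributes at most $q_3^{1/3}$ to $\rho$.
Because $3/8>1/3$, one of three arguments always applies.
\begin{enumerate}
\item We take $W=q_1$ and use \cite{KMS2} at each prime
(Section~\ref{sec-simple}).
\item We take $W=u^2$ and count roots (Section~\ref{sec-square}). Multiple
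roots have probability about $1/B$, where $B$ is the length of the $b$-sum. When
$u$ is large we make $B$ long. This is affordable because the pair $(s_1,s_2)$
has collapsed to one variable, and the balance gives exactly the exponent $3/4$.
\item The whole kernel becomes polynomial, and we use Weyl differencing on
average over the leading coefficient (Section~\ref{sec-weyl}).
\end{enumerate}

Several ingredients are borrowed. Shifts by multiples of a divisor go back to
Heath-Brown \cite{HB}, and polynomial expansions modulo prime powers to
Postnikov \cite{Po}. Discretizing a polynomial phase inside Burgess's method is
an idea used by Heath-Brown and Pierce \cite{HBP}. The shift $n\mapsto n+ab$ was
applied to moduli close to $p_1p_2$ or $p^2$, for $k=2$, in \cite{MQW}.

\subsection*{Notation}

We write $X\la Y$ if $X\ll_\sigma q^{\sigma}Y$ for every $\sigma>0$. For
example, $C^{\omega(q)}\la1$ for fixed $C$, and the number of divisors of $q$ is
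$\la1$. Implied constants may depend on $k$, $\delta$, $l$ and $f$. The symbols
$\E$ and $\Prob$ denote averages and proportions over finite sets. A divisor $h$
of $q$ is \emph{unitary} if $(h,q/h)=1$. We put $\Z_h=\prod_{p\mid h}\Z_p$, and
define $e(y/h)$ for $y\in\Z_h$ by reduction modulo $h$. Haar measure on $\Z_p$
has mass $1$.

\section{Preliminaries}

\subsection{Prime moduli}

We recall from \cite[Def.~2.1]{KMS2} that a $k$-tuple of characters modulo a
prime has \emph{Property NIO} if it satisfies two conditions.
\begin{itemize}
\item There are no divisor $t>1$ of $k$ and characters $\xi_1,\dots,\xi_{k/t}$
such that the tuple consists of the $t$-th roots of the $\xi_i$.
\item If $k$ is even and the tuple is stable under $\chi\mapsto\xi\bar\chi$,
then $\chi_1\cdots\chi_k=\xi^{k/2}$.
\end{itemize}
The trivial tuple has this property.

\begin{definition}\label{def-adm}
A tuple $\bchi$ modulo $q$ is \emph{admissible} if its $p$-component has
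Property NIO whenever $p\,\|\,q$, and is trivial whenever $p^2\mid q$.
\end{definition}

Fix $l\geq2$. We call a subset of $\F_p^{2l}$ \emph{thin} if it lies in a
subvariety of codimension at least $(l-1)/2$ defined by $O(1)$ polynomials of
degree $O(1)$. For $p=O(1)$ every subset is thin.

\begin{proposition}\label{pr-prime}
Let $p$ be prime, let $\bchi$ have Property NIO, and let
$K(x)=\Kl_k(cx;\bchi,p)$ with $p\nmid c$. Put $K(\infty)=0$.

\emph{(1)} We have $|K|\leq k$. For all $t\in\F_p$ and all
$\gamma\neq1$ in $\mathrm{PGL}_2(\F_p)$,
$$
\sum_{x\in\F_p}K(x)e(tx/p)\ll p^{1/2},\qquad
\sum_{x\in\F_p}K(\gamma x)\ov{K(x)}e(tx/p)\ll p^{1/2}.
$$

\emph{(2)} Put $\mathbf K(r,s,\bb)=\prod_{i=1}^lK(s(r+b_i))\ov{K(s(r+b_{i+l}))}$
and
$$
\Sigma(K,\bb)=\sum_{r\in\F_p}\ \sum_{\substack{s_1,s_2\in\F_p^\times\\ s_1\neq s_2}}
\mathbf K(r,s_1,\bb)\ov{\mathbf K(r,s_2,\bb)}.
$$
Then $\Sigma(K,\bb)\ll p^{3/2}$ for all $\bb\in\F_p^{2l}$ outside a thin set.
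\end{proposition}

Part (1) follows from Deligne's Riemann Hypothesis and the properties of
Kloosterman sheaves; see \cite[Prop.~5.1 and 6.1]{KMS2}. Part (2) is
\cite[Th.~4.3]{KMS2}. At the primes exactly dividing $q$, the proof of
Theorem~\ref{th-gen} uses no other information. It therefore applies equally to
other local factors with these properties.

\subsection{Prime powers}

Call a prime power $p^j$ \emph{deep} if $j\geq4v_p(k)+2$. A prime power that is
not deep is either prime or a divisor of $k^5$. The following evaluation is
classical (compare \cite{DF}); we include a proof that covers all primes.

\begin{lemma}\label{lm-root}
Let $p^j$ be deep and put $\nu=v_p(k)$. There is a function $\vartheta\ll1$ on
$\Z_p^\times$, constant on classes modulo $p^{2\nu+1}$, such that
$$
\Kl_k(x;p^j)=\sum_{y\in\Z_p^\times,\ y^k=x}\vartheta(y)e(ky/p^j)\qquad(x\in\Z_p).
$$
If $p\nmid k$ and $j$ is even, then $\vartheta=1$.
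\end{lemma}

\begin{proof}
Let $x$ be a unit and put $h=\lfloor j/2\rfloor>2\nu$. The Kloosterman sum is
$p^{j(k-1)/2}$ times the integral of $e((y_1+\dots+y_k)/p^j)$ over
$y_1,\dots,y_{k-1}\in\Z_p^\times$, where $y_k=x/(y_1\cdots y_{k-1})$. Multiply
each $y_i$ with $i<k$ by $1+p^{j-h}t_i$ and average over $t_i\in\Z_p$. This
restricts the integral to $y_1\equiv\dots\equiv y_k\pmod{p^h}$. On this set
$y_1^k\equiv x\pmod{p^h}$. By Hensel's lemma, exactly one root $y$ of $y^k=x$
satisfies $y\equiv y_1\pmod{p^{\nu+1}}$. Putting $y_i=yz_i$, we obtain the
formula with
$$
\vartheta(y)=p^{j(k-1)/2}\int_\Omega e\bigl(y(z_1+\dots+z_k-k)/p^j\bigr)\,
dz_1\cdots dz_{k-1}.
$$
Here $\Omega$ is defined by $z_1\cdots z_k=1$,
$z_1\equiv\dots\equiv z_k\pmod{p^h}$ and $z_1\equiv1\pmod{p^{\nu+1}}$.

On $\Omega$, Hensel's lemma gives $z_i\equiv1\pmod{p^{h-\nu}}$, and hence
$z_1+\dots+z_k\equiv k\pmod{p^{2h-2\nu}}$. So $\vartheta$ has the stated
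periodicity, and $|\vartheta|\leq p^{(k-1)(\nu+1/2)}$, which is $O(1)$ if
$p\mid2k$. If $p\nmid k$ and $j$ is even, we get $\vartheta=1$. If $p\nmid 2k$
and $j$ is odd, put $z_i=1+p^ht_i$. Then $\vartheta(y)$ is the normalized Gauss
sum modulo $p$ of the form $y\sum_{i\leq i'<k}t_it_{i'}$. Its Hessian determinant
is $ky^{k-1}$, so $|\vartheta(y)|=1$.
\end{proof}

From now on $K(x)=\Kl_k(cx;\bchi,q)$ with $\bchi$ admissible. For a unitary
divisor $h$ of $q$, let $K_h(x)=\Kl_k(c_hx;\bchi_h,h)$, where $\bchi_h$ is the
$h$-component of $\bchi$ and $c_h=c(q/h)^{-k}$. By the Chinese Remainder Theorem,
$K=K_hK_{q/h}$ and $K_h=\prod_{p^j\|h}K_{p^j}$, up to constant factors of modulus
$1$ that we ignore. In particular $K_h\la1$.

Suppose that $h$ is a product of deep prime powers. Lemma~\ref{lm-root} then
gives
\begin{align}
K_h(x)&=\sum_{y^k=c_hx}\vartheta(y)e(ky/h),\label{eq-root}\\
K_h(m_1x)\ov{K_h(m_2x)}&=\sum_{\zeta^k=m_1/m_2}\ \sum_{y^k=c_hm_2x}
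\vartheta(\zeta y)\ov{\vartheta(y)}\,e\bigl(k(\zeta-1)y/h\bigr)\label{eq-pair}
\end{align}
for $m_1,m_2$ coprime to $h$. Here $y$ and $\zeta$ range over $\Z_h^\times$, there
are $\la1$ terms, and $\vartheta\la1$. Note that $\zeta-1$ divides $m_1-m_2$ in
$\Z_h$.

To follow the roots along a progression we use the series
$$
J(z)=(1+k^5z)^{1/k}=\sum_{i\geq0}\gamma_iz^i,\qquad \gamma_i=k^{5i}\binom{1/k}{i}.
$$
Since $k^{2i}\binom{1/k}{i}\in\Z$, each $\gamma_i$ is a non-zero multiple of
$k^{3i}$. For $z\in p\Z_p$ the series converges and $J(z)\equiv1\pmod{k^3p}$.
Thus, if every prime factor of $h$ divides $z\in\Z_h$, then
\begin{equation}\label{eq-move}
\text{replacing $x$ by $x(1+k^5z)$ replaces each root $y$ by $yJ(z)$ and does
not change $\vartheta$.}
\end{equation}
For any positive integer $h$ put
$$
R(h)=\prod_{p^j\|h}p^{\lceil j/5\rceil}.
$$

\begin{lemma}\label{lm-poly}
Let $h$ be a unitary divisor of $q$ and let $x,t\in\Z$. The function
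$b\mapsto K_h(x+k^5R(h)tb)$ on $\Z$ is a linear combination of functions
$e(P(b))$, with $P$ a real polynomial of degree at most $4$. The absolute values
of the coefficients have sum $\la1$.
\end{lemma}

\begin{proof}
If $(x,h)>1$ the function vanishes. Otherwise, the factors $K_{p^j}$ with $p^j$
not deep are constant. For the others apply \eqref{eq-move} with $z=R(h)tb/x$,
noting that $z^5\equiv0\pmod h$.
\end{proof}

\begin{lemma}\label{lm-pv}
For an interval $\cN$ of length $N$ and $m_1,m_2$ coprime to $q$, we have
$$
\sum_{n\in\cN}K(n)\la q^{1/2}\Bigl(1+\frac Nq\Bigr),\qquad
\sum_{n\in\cN}K(m_1n)\ov{K(m_2n)}\la q^{1/2}\Bigl(1+\frac Nq\Bigr)(m_1-m_2,q)^2.
$$
\end{lemma}

\begin{proof}
By completion, it suffices to bound the corresponding sums modulo $p^j\|q$,
twisted by an additive character, by $O(p^{j/2})$ and
$O(p^{j/2}(m_1-m_2,p^j)^2)$. If $p^j$ is not deep, this is trivial or follows
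from Proposition~\ref{pr-prime}. If it is deep, we take $y$ as the variable in
\eqref{eq-root} and \eqref{eq-pair}. It then suffices to prove
$$
\int_{\Z_p^\times}\vartheta'(y)\,e\bigl((\tau y+ty^k)/p^j\bigr)\,dy
\ll p^{-j/2}(\tau,p^j)^2
$$
for $\tau,t\in\Z_p$ and for bounded $\vartheta'$ constant modulo $p^{2\nu+1}$.

Put $h=\lfloor j/2\rfloor$. Translating $y$ by $p^{j-h}\Z_p$ restricts the
integral to $\tau+kty^{k-1}\equiv0\pmod{p^h}$. If this congruence is soluble, it
determines $y^{k-1}$ modulo $p^h/(\tau,p^h)$. Its solutions therefore have
measure $\ll p^{-h}(\tau,p^h)$. This suffices unless $j$ is odd and
$p\nmid2k(k-1)\tau$. In that case there are fewer than $k$ solutions modulo
$p^h$, and none unless $p\nmid t$. Each contributes $p^{-h-1}$ times a quadratic
Gauss sum modulo $p$, which gives $O(p^{-j/2})$.
\end{proof}

\subsection{Counting lemmas}

\begin{lemma}\label{lm-box}
Let $h\mid q$ be squarefree, and let $\bb$ be uniform in $\{1,\dots,B\}^{2l}$.

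\emph{(1)} For a fixed non-zero $\Delta\in\Z[\bb]$ we have
$\Prob(h\mid\Delta(\bb))\la h^{-1}+B^{-1}$.

\emph{(2)} Let $0<\varepsilon<1$, $l\geq10/\varepsilon$ and
$B\geq q^{\varepsilon}$. For each $p\mid h$ let $X_p\subset\F_p^{2l}$ be thin.
Then the product of the primes $p\mid h$ with $\bb\bmod p\in X_p$ exceeds
$q^\varepsilon$ with probability $\ll q^{-2}$.
\end{lemma}

\begin{proof}
(1) We induct on the number of variables; the case of constant $\Delta$ is clear.
View $\Delta$ as a polynomial in its last variable, and let $t$ be the gcd of $h$
with the leading coefficient. A given $t$ occurs with probability
$\la t^{-1}+B^{-1}$. The polynomial then has $\la1$ roots modulo $h/t$, and the
last variable hits one of them with probability $\la t/h+B^{-1}$. Multiply and
sum over $t\mid h$.

(2) We use the Schwartz--Zippel bound (see \cite[Lemma 2.3]{KMS2}): a variety of
dimension $e$ and bounded degree has $O(|S|^e)$ points in a grid $S^{2l}$. If the
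product exceeds $q^\varepsilon$, it has a divisor $t>q^{\varepsilon/2}$ that is
either prime or at most $q^\varepsilon$. A given prime $t$ divides the product
with probability $\ll\min(t,B)^{-(l-1)/2}$. A given $t\leq q^\varepsilon\leq B$
does so with probability $\la t^{-(l-1)/2}$, by the Chinese Remainder Theorem.
Both bounds are $\la q^{-9/4}$, and there are $\la1$ values of $t$.
\end{proof}

\begin{lemma}\label{lm-coll}
Let $1\leq A\leq N\leq q$ and $h\mid q$. Let $n,n'$ range over an interval of
length $N$, and let $a,a'$ range over the integers in $[1,A]$ coprime to $q$.
Then
$$
\Prob\bigl(\bar an\equiv\bar a'n'\ (h)\bigr)\la\frac1h+\frac1{AN}.
$$
\end{lemma}

\begin{proof}
The number of $a$ is at least $\max(1,A\varphi(q)/q-2^{\omega(q)})$, which is
$\gtrapprox A$. Fix $a,a'$ and put $g=(a,a')$. The integer $(a'n-an')/g$ must be
a multiple of $h$ in an interval of length $2AN/g$. Each of its values arises from
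$\ll Ng/\max(a,a')$ pairs $(n,n')$. So the number of solutions is
$$
\ll\sum_{a,a'\leq A}\Bigl(1+\frac{AN}{gh}\Bigr)\frac{Ng}{\max(a,a')}
\ll AN\log2A+\frac{A^2N^2}h.\qedhere
$$
\end{proof}

\section{Applications to primes and to $L$-functions}

In this section we assume Theorem~\ref{th-gen}. We use freely that a condition
$mn\leq X$ in a bilinear form can be removed by Perron's formula, at the cost of
a factor $\log X$.

\begin{proof}[Proof of Corollary~\ref{cor-primes}]
Apply Vaughan's identity with both parameters equal to $q^{1/20}$. By
Lemma~\ref{lm-pv}, the type I sums are $\la q^{3/5}+Xq^{-1/2}$. Split the type II
sums into dyadic boxes. Those with $MN<Xq^{-\delta/2}$ are estimated trivially.
Theorem~\ref{th-gen} applies to the others, with $\min(\delta/2,1/20)$ in place
of $\delta$.
\end{proof}

\subsection{Twists of a cusp form}

The bilinear bound does not cover the range where the variable carrying
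$\lambda_f$ has almost the full length. For this range we need the next result.
Stronger bounds are known for prime moduli \cite{FKM1}, and for squarefree moduli
and high prime powers \cite{Sh}. The proof is an amplification argument in the
style of \cite{IS,FKM1}.

\begin{proposition}\label{pr-twist}
There is an absolute $\eta_1\in(0,1/10)$ such that, for all $q$, all $c$ coprime
to $q$ and all $X\leq q^{1+\eta_1}$,
$$
\sum_{m\leq X}\lambda_f(m)\Kl_3(cm;q)\ll q^{1-\eta_1}.
$$
\end{proposition}

Let $K(m)=\Kl_3(cm;q)$ and write $K(m)=q^{-1/2}\sum_{x\,(q)}U(x)e(mx/q)$. In the
Fourier transform of $\Kl_3$ modulo $p^j$, the sum over $y_3$ is a Ramanujan sum.
Evaluating it gives $U=\prod_{p^j\|q}U_p$, where
$$
U_p(x)=\Kl_2(c_p'/x;p^j)-\mathbf 1_{j=1}\,p^{-3/2}
$$
for some unit $c'_p$, and the first term is read as $0$ if $p\mid x$. For an
integer matrix
$\omega=\left(\begin{smallmatrix}\omega_1&\omega_2\\ \omega_3&\omega_4\end{smallmatrix}\right)$
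with non-zero determinant $n$ coprime to $q$, put
$$
\mathcal S(\omega)=\sum_{\substack{x\ (q)\\ (\omega_1+\omega_3x,q)=1}}U(x)\ov{U(x^*)},
\qquad x^*=\frac{\omega_2+\omega_4x}{\omega_1+\omega_3x}.
$$

\begin{lemma}\label{lm-corr}
If $\omega$ is not scalar, then
$\mathcal S(\omega)\la q^{11/12}\max_i|\omega_i|^4$.
\end{lemma}

\begin{proof}
The polynomial $Q(x)=(\omega_2+\omega_4x)^3(\omega_1+\omega_3x)-n^2x^3$ is zero
exactly when $\omega$ is scalar. Let $C\ll\max|\omega_i|^4$ be its content. It
suffices to bound each local sum by $O(p^{11j/12}(C,p^j))$. Let $j=1$. If
$p\mid C$ the bound is trivial. Otherwise $\omega$ is not scalar modulo $p$, and
Proposition~\ref{pr-prime}(1) applies.

We may now assume that $p^j$ is deep for $k=2$. Put $h=\lfloor j/2\rfloor\geq j/3$.
Expand both factors by Lemma~\ref{lm-root}, with roots $y^2=c'_p/x$ and
$y^{*2}=c'_p/x^*$. By \eqref{eq-move}, translating $x$ by $32p^{j-h}t$ multiplies
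the term $(y,y^*)$ by
$$
e\Bigl(\frac{32t}{p^h}\Bigl(\frac{ny^*}{x^*(\omega_1+\omega_3x)^2}-\frac yx\Bigr)\Bigr).
$$
Average over $t$. Only the terms for which $32$ times the inner difference
vanishes modulo $p^h$ survive. Multiplying this difference by the corresponding
sum gives $32Q(x)\equiv0\pmod{p^h}$. Over $\ov\Q_p$, the polynomial $Q/C$ is a
product of four primitive polynomials of degree at most $1$. One of them must
have absolute value $\ll(p^{-h}(C,p^h))^{1/4}$ at $x$. This confines $x$ to a set
of measure $\ll(p^{-h}(C,p^h))^{1/4}$, and the local bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-twist}]
Let $Z$ be a small fixed power of $q$. We discard $m\leq q/Z$, split dyadically
and smooth the cutoffs. It is then enough to show that
\begin{equation}\label{eq-smooth}
\sum_m\lambda_f(m)K(m)V(m/X)\la Z^{14}q^{1-1/192}
\end{equation}
when $q/Z\leq X\leq qZ$ and $V$ is supported in $[1,2]$ with $V^{(i)}\ll_iZ^i$.

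Let $\kappa$ be the weight of $f$, let
$G=\mathrm{GL}_2^+(\mathbf R)/\mathbf R^\times$, and let $\Phi(g)=(f|_\kappa g)(i)$.
This is a bounded function on $G$. Put
$\sigma_x=\left(\begin{smallmatrix}1&x\\0&q\end{smallmatrix}\right)$ and
$g=\left(\begin{smallmatrix}q/X&q\xi/X\\0&1\end{smallmatrix}\right)$ with $\xi$
real. With $V_0(t)=t^{(\kappa-1)/2}e^{-2\pi t}$, the Fourier expansion of $f$ gives
$$
S(\xi):=\sum_{0\leq x<q}U(x)\Phi(\sigma_xg)
=\Bigl(\frac qX\Bigr)^{1/2}\sum_m\lambda_f(m)K(m)V_0\Bigl(\frac mX\Bigr)e\Bigl(\frac{m\xi}X\Bigr).
$$
The Fourier transform of $V/V_0$ is $\ll(1+|\xi|/Z)^{-10}$. So \eqref{eq-smooth}
follows once we prove
\begin{equation}\label{eq-sxi}
S(\xi)\la H^4q^{1-1/192},\qquad H=Z(1+|\xi|)^2.
\end{equation}

By the mean value property of holomorphic functions, there is a continuous,
compactly supported $\phi$ on $G$, depending only on $\kappa$, such that
$\Phi(g')=\int_G\Phi(g'h)\phi(h)\,dh$ for all $g'$. Let $\Gamma$ be the image of
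$\Gamma_0(q)$ in $G$. Then
$$
S(\xi)=\int_{\Gamma\backslash G}\Phi\Psi,\qquad
\Psi(h)=\sum_xU(x)\sum_{\gamma\in\Gamma}\phi(g^{-1}\sigma_x^{-1}\gamma h).
$$
For $n$ coprime to $q$, let $\mathcal H_n\subset G$ be the image of the integer
matrices of determinant $n$ whose lower left entry is divisible by $q$. Put
$T_n\Psi(h)=\sum_{\beta\in\Gamma\backslash\mathcal H_n}\Psi(\beta h)$. These Hecke
operators are real and self-adjoint. For primes $\ell,\ell'$ they satisfy
$T_\ell T_{\ell'}=T_{\ell\ell'}+\mathbf 1_{\ell=\ell'}\ell\,T_1$ and
$T_\ell\Phi=\ell^{1/2}\lambda_f(\ell)\Phi$.

Let $L=q^{1/96}$ and $T=\sum\lambda_f(\ell)T_\ell$, summed over the primes
$L<\ell\leq2L$ not dividing $q$. By the Rankin--Selberg prime number theorem, the
eigenvalue of $T$ on $\Phi$ is $\gg L^{3/2}/\log L$. Since $\|\Phi\|_2^2\la q$,
Cauchy's inequality gives
$$
|S(\xi)|^2\la qL^{-3}\langle T^2\Psi,\Psi\rangle.
$$
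Put $\phi^*(t)=\int_G\phi(th)\ov{\phi(h)}\,dh$. Unfolding gives
$$
\langle T_n\Psi,\Psi\rangle=\sum_{x,x'}U(x)\ov{U(x')}\sum_{\beta\in\mathcal H_n}
\phi^*(g^{-1}\sigma_x^{-1}\beta\sigma_{x'}g).
$$
The matrix $\omega=\sigma_x^{-1}\beta\sigma_{x'}$ is integral. Conversely, an
integer matrix $\omega$ of determinant $n$ arises in this way exactly when
$(\omega_1+\omega_3x)x'\equiv\omega_2+\omega_4x\pmod q$. As $(n,q)=1$, this forces
$\omega_1+\omega_3x$ to be a unit. Hence
$$
\langle T_n\Psi,\Psi\rangle=\sum_{\pm\omega,\ \det\omega=n}\phi^*(g^{-1}\omega g)\mathcal S(\omega).
$$
For $n\leq4L^2$, only matrices with entries $\ll LH$ contribute. We use
$\mathcal S(\omega)\la q$ for scalar $\omega$ and Lemma~\ref{lm-corr} for the
others. This gives $\langle T^2\Psi,\Psi\rangle\la L^2q+L^2(LH)^8q^{11/12}$, and
\eqref{eq-sxi} follows.
\end{proof}

\subsection{The dual sum}

Let $\mathfrak g(\chi)$ be the normalized Gauss sum, and put
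$$
\mathcal G(x;q)=\sideset{}{^*}\sum_{\chi\ (q)}\mathfrak g(\chi)^3\bar\chi(x).
$$
Define $g_h$ by
$\sum g_h(t)t^{-s}=\prod_{p\mid h}(1-p^{-s})(1-\lambda_f(p)p^{-s}+p^{-2s})$. Then
\begin{equation}\label{eq-sieve}
d_f(n)\mathbf 1_{(n,h)=1}=(d_f\star g_h)(n),\qquad\sum_t|g_h(t)|\leq8^{\omega(h)}.
\end{equation}

\begin{proposition}\label{pr-dual}
There is an absolute $\eta_2\in(0,1)$ such that, for all $q$, all $c$ coprime to
$q$ and all $Y>0$,
$$
\sum_{n\leq Y}d_f(n)\mathcal G(cn;q)\ll q^{3/2-\eta_2}\bigl((Y/q)^{3/4}+(Y/q)^2\bigr).
$$
\end{proposition}

\begin{proof}
We first show that, for some absolute $\theta>0$,
\begin{equation}\label{eq-dual}
\sum_{mr\leq Y}\lambda_f(m)\Kl_3(cmr;q)\ll q^{1-\theta/2}(1+Y/q)^2.
\end{equation}
This is trivial for $Y>q^{1+\theta}$. Otherwise put $\delta=\eta_1/2$ and take
$\theta=c_0\delta^2/2$, where we may assume $c_0\leq1$. The terms with
$r\leq q^\delta$ contribute $O(q^{1-\delta})$ by Proposition~\ref{pr-twist}. Those
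with $m\leq q^\delta<r$ contribute $O(q^{2/3})$ by Lemma~\ref{lm-pv}. Split the
remaining terms into dyadic boxes. Boxes with at most $q^{9/10}$ terms are
estimated trivially. The others are $\la Yq^{-2\theta}$ by Theorem~\ref{th-main}.
This proves \eqref{eq-dual}.

Opening the Gauss sums gives, for $p\nmid x$,
$$
\mathcal G(x;p^j)=\varphi(p^j)p^{-j/2}\Kl_3(x;p^j)+\mathbf 1_{j=1}\,p^{-3/2}.
$$
The functions $\mathcal G$ and $\Kl_3$ have the same twisted multiplicativity.
Therefore
$$
\mathcal G(x;q)=\sum_hh^{-3/2}\frac{\varphi(q/h)}{(q/h)^{1/2}}\,
\mathbf 1_{(x,h)=1}\Kl_3(\bar h^3x;q/h),
$$
where $h$ runs over the squarefree unitary divisors of $q$. By \eqref{eq-sieve}
and \eqref{eq-dual} modulo $q/h$, the sum in the proposition is
$$
\la\max_h\ q^{1/2}h^{-2}(q/h)^{1-\theta/2}(1+hY/q)^2\leq q^{3/2-\theta/2}(1+Y/q)^2.
$$
For $Y\leq q$ it is also trivially $\la q^{3/2}(Y/q)$. A weighted geometric mean
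of the two bounds gives the result, with $\eta_2=\theta/10$.
\end{proof}

\subsection{Proofs of Theorems \ref{th-moment} and \ref{th-ap}}

For primitive $\chi$ modulo $q>1$, the function
$\mathcal L(\chi,s)=L(f\otimes\chi,s)L(\chi,s)=\sum d_f(n)\chi(n)n^{-s}$ is entire.
It satisfies
$$
\mathcal L(\chi,1-s)=\iota_\pm\,\mathfrak g(\chi)^3q^{3s-3/2}
\frac{L_\pm(s)}{L_\pm(1-s)}\mathcal L(\bar\chi,s).
$$
The gamma factor $L_\pm$ and the unimodular constant $\iota_\pm$ depend only on
$f$ and on the sign $\chi(-1)=\pm1$. We separate the two signs by inserting
$\frac12(1\pm\chi(-1))$. We also use the standard bound
$|\sum^*_{\chi}\chi(n)|\leq(q,n-1)$.

\begin{proof}[Proof of Theorem~\ref{th-moment}]
Put $\theta=\eta_2/2$. The approximate functional equation \cite[Th.~5.3]{IK} reads
$$
\mathcal L(\chi,1/2)=\sum_n\frac{d_f(n)\chi(n)}{n^{1/2}}V_\pm\Bigl(\frac n{q^{2-\theta}}\Bigr)
+\iota_\pm\mathfrak g(\chi)^3\sum_n\frac{d_f(n)\bar\chi(n)}{n^{1/2}}V_\pm\Bigl(\frac n{q^{1+\theta}}\Bigr),
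$$
where $V_\pm(y)=1+O(y^{1/4})$ and $y^iV_\pm^{(i)}(y)\ll(1+y)^{-10}$. Sum over
$\chi$. In the first sum, $n=1$ gives $\varphi^*(q)(1+O(q^{-1/4}))$. The terms
$n\geq2$ give
$$
\ll\sum_{\pm}\sum_{n\geq2}\frac{|d_f(n)|\,(q,n\pm1)}{n^{1/2}}
\Bigl(1+\frac n{q^{2-\theta}}\Bigr)^{-10}\la q^{1-\theta/2}.
$$
The second sum produces $\mathcal G(\pm n;q)$. By Proposition~\ref{pr-dual} and
partial summation, it contributes $\ll q^{1-\eta_2+3\theta/2}=q^{1-\theta/2}$.
Finally, $\varphi^*(q)\gtrapprox q$ for $q\not\equiv2\pmod4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-ap}]
In this proof $\la$ absorbs factors $x^{o(1)}$. Let $\theta>0$ be small,
$q\leq x^{1/2+\theta}$ and $Z=x^\theta$. Choose $V$ supported in $[1/Z,1]$, equal
to $1$ on $[2/Z,1-1/Z]$, with $V^{(i)}\ll_iZ^i$. Replacing the cutoff $n\leq x$ by
$V(n/x)$ costs $\la x^{1-\theta}/q$. Expand in characters, sort them by conductor,
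and use \eqref{eq-sieve}. It then suffices to prove
$$
S:=\sideset{}{^*}\sum_{\chi\ (h)}\bar\chi(c)\sum_nd_f(n)\chi(n)V(n/X)\la x^{1-\theta}
$$
for $1<h\leq x^{1/2+\theta}$, $(c,h)=1$ and $X\leq x$. We have
$S\la\sum_{n\leq X}(h,n-c)\la X+h$, so we may assume $X\geq x^{1-\theta}$.

By Mellin inversion and the functional equation, the inner sum equals
$$
\mathfrak g(\chi)^3\frac X{h^{3/2}}\sum_nd_f(n)\bar\chi(n)\check V_\pm\Bigl(\frac{nX}{h^3}\Bigr),
\qquad
\check V_\pm(y)=\frac{\iota_\pm}{2\pi i}\int_{(2)}\widetilde V(1-s)\frac{L_\pm(s)}{L_\pm(1-s)}y^{-s}ds.
$$
Moving the contour gives $y\check V_\pm'(y)\ll Z^{O(1)}\min(y^{-1/2},y^{-3})$,
where the exponent of $Z$ is absolute. Proposition~\ref{pr-dual} and partial
summation now give
$$
S\ll Z^{O(1)}Xh^{-\eta_2}\bigl((h^2/X)^{3/4}+(h^2/X)^2\bigr).
$$
The right-hand side increases with $h$, so it is $\ll x^{1-\eta_2/2+O(\theta)}$.
This is enough for small $\theta$.
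\end{proof}

\section{Reduction to sums over short progressions}\label{sec-red}

We begin the proof of Theorem~\ref{th-gen}. We may assume that $\delta\leq1/100$
and that $q$ is large in terms of $k$ and $\delta$. By symmetry, and by cutting
long intervals into pieces of length $q$, we may also assume $M\leq N\leq q$. Fix
$$
\varepsilon=10^{-4}\delta\leq10^{-6},\qquad l=\lceil10/\varepsilon\rceil,
$$
and put
$$
C(m_1,m_2)=\E_{n\in\cN}K(m_1n)\ov{K(m_2n)},\qquad
\cC=\E_{m_1,m_2\in\cM}|C(m_1,m_2)|.
$$
Apply Cauchy's inequality in $n$ and then in $(m_1,m_2)$. Since $C(m_1,m_2)\la1$,
we obtain
$$
\mathcal B(K,\bal,\bbe)\la\|\bal\|_2\|\bbe\|_2(MN)^{1/2}\cC^{1/4}.
$$
As $\varepsilon/l\gg\delta^2$, the theorem will follow from
\begin{equation}\label{eq-goal}
\cC\la q^{-\varepsilon/2l}.
\end{equation}

Call $(m_1,m_2)$ \emph{good} if $(m_1m_2,q)=1$ and $(m_1-m_2,q)\leq q^\varepsilon$.
If $(m_1m_2,q)>1$ then $C(m_1,m_2)=0$. A given $t\mid q$ divides $m_1-m_2$ with
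probability at most $1/t+1/M$. So the pairs that are not good contribute
$\la q^{-\varepsilon}$ to $\cC$.

If $N\geq q^{1/2+\delta/2}$, then \eqref{eq-goal} follows from Lemma~\ref{lm-pv}.
We assume the contrary from now on. The hypotheses of the theorem then give
\begin{equation}\label{eq-sizes}
(MN)^2\geq q^{1+2\delta}(q/d)^{1/2},\qquad M^2\geq q^{\delta}(q/d)^{1/2},\qquad
N\geq q^{0.373}.
\end{equation}

Let $W$ be a unitary divisor of $q$ coprime to $k$. We make one of the two choices
\begin{equation}\label{eq-choice}
(\rho,D)=(k^5R(q/W),\,4)\qquad\text{or}\qquad(\rho,D)=(q/W,\,0).
\end{equation}
In both cases $(\rho,W)=1$. Let $A$ and $B$ be positive integers with
\begin{equation}\label{eq-AB}
B\geq q^\varepsilon,\qquad \rho AB\ll Nq^{-\varepsilon}.
\end{equation}
Let $\cP$ be the set of the $B^{5D}$ polynomials $\sum_{i=1}^D\theta_ib^i$ with
$\theta_i\in B^{-5}\Z\cap[0,1)$. For $r,s_1,s_2$ modulo $W$, put
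$$
T(r,s_1,s_2)=\max_{P\in\cP}\Bigl|\E_{1\leq b\leq B}\,e(P(b))K_W(s_1(r+b))\ov{K_W(s_2(r+b))}\Bigr|.
$$

\begin{lemma}\label{lm-shift}
Let $n$ range over $\cN$, and let $a$ range over the integers in $[1,A]$ coprime
to $q$. Then
$$
C(m_1,m_2)\la q^{-\varepsilon}+\E_{n,a}T(r,s_1,s_2),\qquad\text{where }
r=\ov{\rho a}\,n,\quad s_i=\rho am_i.
$$
\end{lemma}

\begin{proof}
Replace $n$ by $n+\rho ab$ and average over $a$ and $b$. By \eqref{eq-AB}, this
changes $C(m_1,m_2)$ by $\la q^{-\varepsilon}$. Modulo $W$ we have
$m_i(n+\rho ab)\equiv s_i(r+b)$. As a function of $b$, the factor coming from
$K_{q/W}$ is a combination of phases of degree at most $D$, with total weight
$\la1$. This is Lemma~\ref{lm-poly} when $D=4$, and it is clear when $D=0$. On
$[1,B]$, each such phase equals $e(P(b))$ for some $P\in\cP$, up to a constant
factor and an error $O(1/B)$.
\end{proof}

To choose $W$, we factor $q$ into pairwise coprime parts:
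$$
q=q_0\,q_1\,u^2\,q_3.
$$
Here $q_1$ is the product of the primes $p\nmid kd$ with $p\,\|\,q$, and $u$ is
the product of the primes $p\nmid kd$ with $p^2\,\|\,q$. The factor $q_3$ is the
product of the deep $p^j\,\|\,q$ with $j\geq3$. The remaining factor $q_0$ divides
$k^5d^2$. We have
\begin{equation}\label{eq-fact}
q_1u^2\leq q/d,\qquad R(q_0)\ll d,\qquad R(q_1u^2)=q_1u,\qquad R(q_3)\leq q_3^{1/3}.
\end{equation}

\section{Cancellation from the simple prime factors}\label{sec-simple}

\begin{proposition}\label{pr-simple}
If $q_1\geq q^{1/200}$ and $R(q/q_1)\leq Nq^{-1/100}$, then \eqref{eq-goal} holds.
\end{proposition}

\begin{proof}
It suffices to treat the good pairs with a fixed value of
$g=(m_1-m_2,q_1)\leq q^\varepsilon$. Take $W=q_1/g$ and the first choice in
\eqref{eq-choice}, so that $\rho=k^5gR(q/q_1)$. Take
$B=\lceil q^\varepsilon\rceil$ and $A=\lceil N/(\rho q^{2\varepsilon})\rceil$.
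Then \eqref{eq-AB} holds.

For our pairs, $s_1s_2(s_1-s_2)$ is a unit modulo $W$. Let $T'$ equal $T$ on such
triples and $0$ elsewhere. Let $\pi$ be the distribution of $(r,s_1,s_2)$ when
$(n,a,m_1,m_2)$ is uniform. H\"older's inequality gives
\begin{equation}\label{eq-holder}
(\E\,T')^{2l}\leq\Bigl(\sum\pi\,T'^{\,l}\Bigr)^2\leq\sum\pi^2\cdot\sum T'^{\,2l}.
\end{equation}
For fixed $a$, the residue $s_i$ determines $m_i$ modulo $W$. So
Lemma~\ref{lm-coll} gives
$$
\sum\pi^2\la\Bigl(\frac1W+\frac1{AN}\Bigr)\Bigl(\frac1M+\frac1W\Bigr)^2.
$$

In the last sum of \eqref{eq-holder}, replace the maximum over $\cP$ by a sum,
expand the power, and use the Chinese Remainder Theorem. The phases $e(P(b_i))$ do
not depend on $(r,s_1,s_2)$, so
$$
\sum T'^{\,2l}\leq B^{20}\,\E_{\bb}\prod_{p\mid W}|\Sigma(K_p,\bb)|.
$$
Let $t(\bb)$ be the product of the primes $p\mid W$ for which $\bb$ lies in the
thin set of Proposition~\ref{pr-prime}(2). At these primes we use the trivial
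bound $\Sigma(K_p,\bb)\ll p^3$. The product is then $\la W^{3/2}t(\bb)^{3/2}$, and
Lemma~\ref{lm-box}(2) gives $\E\,t(\bb)^{3/2}\ll q^{2\varepsilon}$. Altogether,
$$
(\E\,T')^{2l}\la q^{22\varepsilon}\Bigl(\frac{W^{1/2}}{M^2}+\frac{W^{3/2}}{ANM^2}+\frac1{W^{1/2}}\Bigr).
$$
We have $W\leq q/d$ and $\rho\ll q/W$. By \eqref{eq-sizes}, the first term in
brackets is at most $q^{-\delta}$, and the second is
$\ll W^{1/2}q^{1+2\varepsilon}(MN)^{-2}\leq q^{-\delta}$. The third is at most
$q^{-1/500}$. Hence $(\E\,T')^{2l}\la q^{-\varepsilon}$, and Lemma~\ref{lm-shift}
completes the proof.
\end{proof}

\section{Cancellation from the squares of primes}\label{sec-square}

We first need a polynomial that detects linear relations between $k$-th roots.
Consider
$$
\prod_{\zeta_2^k=\dots=\zeta_{2l}^k=1}
\bigl(y_1+\zeta_2y_2+\dots+\zeta_ly_l-\zeta_{l+1}y_{l+1}-\dots-\zeta_{2l}y_{2l}\bigr),
$$
where the $\zeta_i$ are complex roots of unity. This product has integer
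coefficients and is a polynomial in $y_1,y_2^k,\dots,y_{2l}^k$. It is homogeneous
of degree divisible by $k$, so it equals $F_0(y_1^k,\dots,y_{2l}^k)$ for a
homogeneous $F_0$ with integer coefficients. It is divisible in
$\Z[y_1,\dots,y_{2l}]$ by $y_1+\dots+y_l-y_{l+1}-\dots-y_{2l}$. Put
$$
F(r,\bb)=F_0(r+b_1,\dots,r+b_{2l}).
$$

\begin{lemma}\label{lm-F}
\emph{(1)} There is a non-zero $\Delta\in\Z[\bb]$ in the ideal of $\Z[r,\bb]$
generated by $F$ and $\partial F/\partial r$.

\emph{(2)} The set of $\bb\in\F_p^{2l}$ for which $F(\cdot,\bb)$ is the zero
polynomial is thin.
\end{lemma}

\begin{proof}
(1) The linear factors above are pairwise non-proportional, so $F_0$ is
squarefree. By a linear change of variables, $F$ is squarefree in $\Q[r,\bb]$,
and hence in $\Q(\bb)[r]$. It is therefore coprime to its derivative there. Clear
denominators in a B\'ezout identity.

(2) We argue as in \cite[Lemma 7.4]{KMS2}. Let $\bb$ be a complex point with a
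coordinate $b_i$ different from all the others. Expand the roots
$(r+b_{i'})^{1/k}$ in powers of $(r+b_i)^{1/k}$. Only the root with $i'=i$ involves
a fractional power of $r+b_i$, so none of the linear factors vanishes. Thus the
coefficients of $F(\cdot,\bb)$ define a complex variety on which every coordinate
is repeated. Its dimension is at most $l$, and the same holds modulo every large
prime.
\end{proof}

\begin{lemma}\label{lm-square}
Let $W=u^2$. For either choice in \eqref{eq-choice}, and for $A,B$ satisfying
\eqref{eq-AB},
$$
\cC\la q^{-\varepsilon}+\mathcal E^{1/2l},\qquad
\mathcal E=q^{3\varepsilon}B^{5D}\Bigl(1+\frac{u^2}M\Bigr)
\Bigl(\frac1{AN}+\frac1{uB}+\frac1{u^2}\Bigr).
$$
\end{lemma}

\begin{proof}
We use Lemma~\ref{lm-shift}. Since $(u,k)=1$, formula \eqref{eq-pair} holds with
$\vartheta=1$, and its roots may be taken in $(\Z/W\Z)^\times$. Thus $T=0$ unless
$m_1m_2$ is a unit modulo $W$, and in that case
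$$
T(r,s_1,s_2)\leq\sum_{\zeta^k\equiv m_1/m_2}T^*\bigl(r,s_2,k(\zeta-1)\bigr),
$$
where
$$
T^*(r,s,\tau)=\max_{P\in\cP}\Bigl|\E_b\,e(P(b))\sum_{y^k\equiv c_Ws(r+b)}e(\tau y/W)\Bigr|.
$$
Fix $n$, $a$ and $m_2$. The residue $\tau=k(\zeta-1)$ determines $m_1$ modulo $W$.
Hence
$$
\E_{m_1}T^{2l}\la\Bigl(\frac1M+\frac1W\Bigr)\sum_{\tau\ (W)}T^*(r,s_2,\tau)^{2l}.
$$
Replace the maximum by a sum and expand the power. The sum over $\tau$ detects the
relation $y_1+\dots+y_l\equiv y_{l+1}+\dots+y_{2l}\pmod W$, where
$y_i^k\equiv c_Ws_2(r+b_i)$. Since $F_0$ is homogeneous, this relation implies
$W\mid F(r,\bb)$. Each $\bb$ gives $\la1$ tuples of roots, so
\begin{equation}\label{eq-m1}
\E_{m_1}T^{2l}\la B^{5D}\Bigl(1+\frac WM\Bigr)\Prob_{\bb}\bigl(W\mid F(r,\bb)\bigr).
\end{equation}

We now average over $r=\ov{\rho a}\,n$. Call $r$ \emph{typical} if, for every
$h\mid W$, its class modulo $h$ has probability at most
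$q^\varepsilon(1/h+1/(AN))$. By Lemma~\ref{lm-coll} and Markov's inequality, the
other $r$ contribute $\la q^{-\varepsilon}$ to $\E\,T$. By H\"older's inequality
and \eqref{eq-m1}, it remains to show that
\begin{equation}\label{eq-roots}
\Prob_{r,\bb}\bigl(r\text{ is typical and }W\mid F(r,\bb)\bigr)
\la q^{3\varepsilon}\Bigl(\frac1{AN}+\frac1{uB}+\frac1{u^2}\Bigr).
\end{equation}

Fix $\bb$ and write $u=u_0u_1u_2$. Here $u_0$ is the product of the primes modulo
which $F(\cdot,\bb)$ is the zero polynomial, and $u_1=(\Delta(\bb),u/u_0)$. By
Lemmas \ref{lm-F}(2) and \ref{lm-box}(2), the event $u_0>q^\varepsilon$ has
probability $\ll q^{-2}$, and we discard it.

For $p\mid u_1$, the polynomial $F(\cdot,\bb)$ has $O(1)$ roots modulo $p$. For
$p\mid u_2$, its roots modulo $p$ are simple, so it has $O(1)$ roots modulo $p^2$.
Hence $r$ lies in one of $\la1$ classes modulo
$$
h=u_1u_2^2=\frac{u^2}{u_0^2u_1}\geq\frac{u^2}{q^{2\varepsilon}(\Delta(\bb),u)}.
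$$
The typical $r$ in these classes have total probability
$$
\la q^{3\varepsilon}\Bigl(\frac1{AN}+\frac{(\Delta(\bb),u)}{u^2}\Bigr).
$$
Finally, Lemma~\ref{lm-box}(1) gives
$\E_{\bb}(\Delta(\bb),u)\leq\sum_{t\mid u}t\,\Prob(t\mid\Delta(\bb))\la1+u/B$.
This proves \eqref{eq-roots}.
\end{proof}

\begin{proposition}\label{pr-square}
If $R(q/q_1)>Nq^{-1/100}$, then \eqref{eq-goal} holds.
\end{proposition}

\begin{proof}
Put $R_3=R(q_3)$. By \eqref{eq-fact} and \eqref{eq-sizes}, the hypothesis gives
$uR_3\gg Nq^{-0.02}\geq q^{0.353}$. On the other hand,
$$
(uR_3)^2(q_1R_3)\leq q.
$$
It follows that $q_1R_3\ll q^{0.3}$ and $u\geq(uR_3)^3/q$. Therefore
\begin{equation}\label{eq-u}
R(q/u^2)\ll dq_1R_3\ll q^{0.31},\qquad u\gg N^3q^{-1.06}\geq q^{0.05}.
\end{equation}
We choose the parameters in Lemma~\ref{lm-square} so that
$\mathcal E\ll q^{-\varepsilon}$.

\smallskip
\textbf{Case 1} ($u\leq Mq^{-30\varepsilon}$). Take $\rho=k^5R(q/u^2)$, $D=4$,
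$A=1$ and $B=\lceil q^\varepsilon\rceil$. Condition \eqref{eq-AB} holds by
\eqref{eq-u}. Since $N\geq u$, we get
$$
\mathcal E\ll q^{23\varepsilon}\Bigl(\frac1u+\frac uM\Bigr)\ll q^{-\varepsilon}.
$$

\textbf{Case 2} ($u>Mq^{-30\varepsilon}$). Now $B$ must be long, so we cannot
afford polynomial phases. Take $\rho=q/u^2$, $D=0$ and
$$
A=\Bigl\lceil\frac{q^{4\varepsilon}u^2}{MN}\Bigr\rceil,\qquad
B=\Bigl\lceil\frac{q^{31\varepsilon}u}{M}\Bigr\rceil\geq q^\varepsilon.
$$
Since $u^2\geq M$, we have
$\mathcal E\ll q^{3\varepsilon}(q^{-4\varepsilon}+q^{-31\varepsilon}+M^{-1})\ll q^{-\varepsilon}$.
To check \eqref{eq-AB}, we compute
$$
\frac{\rho AB}N\ll\frac{q^{1+31\varepsilon}}{uMN}+\frac{q^{1+35\varepsilon}u}{(MN)^2}.
$$
The second term is at most $q^{-\delta}$, by \eqref{eq-sizes} and the bound
$u\leq(q/d)^{1/2}$. For the first term, note that $MN\geq q^{0.7475}$. By
\eqref{eq-u} and the assumption of this case,
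$$
u^4\gg(MN)^3q^{-1.06-90\varepsilon}\geq q^{1.18}.
$$
Hence $uMN\gg q^{1.04}$, and \eqref{eq-AB} holds.
\end{proof}

\section{Cancellation from polynomial phases}\label{sec-weyl}

\begin{proposition}\label{pr-weyl}
If $q_1<q^{1/200}$ and $R(q/q_1)\leq Nq^{-1/100}$, then \eqref{eq-goal} holds.
\end{proposition}

\begin{proof}
Let $h$ be the product of all the deep $p^j\,\|\,q$. Since $q/h\leq q_0q_1$, we
have $h\geq q^{1/2}$. Also $R(q)\leq Nq^{-1/200}$.

We first choose a step for which the leading coefficient of the phase has a
denominator of moderate size. Put $w_i=h/(h,R(q)^i)$. Then $w_1\geq h^{1/2}$ and
$w_5=1$. Put $\theta_i=10^{-1-i}$, and let $D\in\{1,2,3,4\}$ be the largest index
with $w_D\geq q^{\theta_D}$. Set
$$
\rho=R(q)w_{D+1},\qquad w=h/(h,\rho^D).
$$
Then $h\mid\rho^{D+1}$, and hence $w\mid\rho$. Since $w_{D+1}<q^{\theta_{D+1}}$, we
have
\begin{equation}\label{eq-w}
q^{6\varepsilon}\leq q^{0.6\,\theta_D}\leq w_D/w_{D+1}^D\leq w\leq\rho\leq Nq^{-1/250}.
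\end{equation}

Let $(m_1,m_2)$ be good, and put $B=\lceil q^\varepsilon\rceil$. In $C(m_1,m_2)$,
replace $n$ by $n+k^5\rho b$ and average over $1\leq b\leq B$. The error is
$\la q^{-\varepsilon}$. Only $n$ coprime to $q$ contribute, and the factors
$K_{q/h}$ do not depend on $b$. By \eqref{eq-pair} and \eqref{eq-move},
\begin{equation}\label{eq-weyl}
C(m_1,m_2)\la q^{-\varepsilon}+\sum_{\zeta^k=m_1/m_2}\E_n\sum_{y^k=c_hm_2n}
\Bigl|\E_b\,e\Bigl(\frac{k(\zeta-1)yJ(\rho b/n)}h\Bigr)\Bigr|.
\end{equation}
Fix $\zeta$. Modulo $1$, the phase is a polynomial in $b$ of degree at most $D$.
Its coefficient of $b^D$ is $\lambda t/w$, where
$$
t\equiv yn^{-D},\qquad\lambda\equiv k\gamma_D(\zeta-1)\frac{\rho^D}{(h,\rho^D)}\pmod w.
$$
The last fraction is coprime to $w$, and $\zeta-1$ divides $m_1-m_2$. Hence
$(\lambda,w)\ll q^\varepsilon$.

By Weyl differencing \cite[Prop.~8.2]{IK}, the $2^{D-1}$-th power of the absolute
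value in \eqref{eq-weyl} is $\ll\Xi(t)$, where
$$
\Xi(t)=\frac1B+\frac1{B^D}\sum_{0<|v_1|,\dots,|v_{D-1}|<B}
\min\Bigl(B,\Bigl\|\frac{D!\,v_1\cdots v_{D-1}\lambda t}w\Bigr\|^{-1}\Bigr).
$$
A given $t$ forces $n^{kD-1}\equiv c_hm_2t^{-k}\pmod w$. As $kD-1\geq1$, this
congruence has $\la1$ solutions modulo $w$. Since $w\leq N$, each $t$ therefore
arises from $\la N/w$ pairs $(n,y)$. So
$$
\E_n\sum_y\Xi(t)\la\E_{t\ (w)}\,\Xi(t).
$$
For any integer $v$, the average of $\min(B,\|vt/w\|^{-1})$ over $t$ modulo $w$ is
$\ll B(v,w)/w+\log q$. In our case $(v,w)\ll B^3q^\varepsilon$, so this average is
$\ll\log q$ by \eqref{eq-w}. Thus $\E_t\,\Xi(t)\la1/B$. H\"older's inequality in
\eqref{eq-weyl} now gives $C(m_1,m_2)\la q^{-\varepsilon/8}$, which implies
\eqref{eq-goal}.
\end{proof}

\section{Conclusion of the proof}

\begin{proof}[Proof of Theorems \ref{th-main} and \ref{th-gen}]
Section~\ref{sec-red} reduced Theorem~\ref{th-gen} to the bound \eqref{eq-goal}
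under the assumptions \eqref{eq-sizes}. If $R(q/q_1)>Nq^{-1/100}$, this bound is
Proposition~\ref{pr-square}. Otherwise it is Proposition~\ref{pr-simple} when
$q_1\geq q^{1/200}$, and Proposition~\ref{pr-weyl} when $q_1<q^{1/200}$. In every
case
$$
\mathcal B(K,\bal,\bbe)\ll\|\bal\|_2\|\bbe\|_2(MN)^{1/2}q^{-\varepsilon/10l}.
$$
Since $\varepsilon=10^{-4}\delta$ and $l\leq11/\varepsilon$, this is
\eqref{eq-main} with an absolute constant $c_0$. Taking $d=1$ gives
Theorem~\ref{th-main}.
\end{proof}

\end{document}
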